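# Quasianalyticity, Carleman Classes, and O-Minimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Rolin, Speissegger and Wilkie, a quasianalytic Carleman class generates an o-minimal structure if its weight sequence is strongly log-convex. We show that quasianalyticity alone does not suffice. A quasianalytic function on a square can have a Cantor set as its zero set, can violate the Łojasiewicz inequality, and can define the integers. We then decide o-minimality for every log-convex weight sequence that dominates the factorials. If a variant of Carleman's series diverges, the structure is o-minimal and polynomially bounded. Otherwise it defines the integers. The same series decides whether finitely many such classes lie in a common o-minimal structure.

## Introduction and Main Results

**Carleman classes** are rings of smooth functions given by bounds on the derivatives. We call $M=(M_k)_{k\ge 0}$ a **weight sequence** if
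$$M_0=1,\qquad M_k\ge k!,\qquad M_k^2\le M_{k-1}M_{k+1}\quad (k\ge 1).$$
Put $I:=[-1,1]$. The class $\mathcal C_M^n$ consists of the functions $I^n\to\mathbb R$ with a smooth extension $f$ to an open neighbourhood on which, for some $A>0$,
$$|\partial^\alpha f|\le A^{|\alpha|+1}M_{|\alpha|}\quad\text{for all }\alpha .$$
It contains the analytic functions. We call $M$ **quasianalytic** if no nonzero function of the class is flat at a point. By the Denjoy–Carleman theorem this happens exactly when $\sum_k M_k^{-1/k}=\infty$. Thilliez [14] surveys the subject.

Let $\mathbb R_M$ be the expansion of the real field by the graphs of all functions in all $\mathcal C^n_M$. Rolin, Speissegger and Wilkie [12] proved that $\mathbb R_M$ is o-minimal if $M$ is quasianalytic and **strongly log-convex**, meaning that $M_k/k!$ is log-convex. Under the same hypotheses Bierstone and Milman [1] obtained resolution of singularities and the Łojasiewicz inequalities.

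Strong log-convexity plays no role in the Denjoy–Carleman theorem. It makes the class closed under composition and implicit functions, and such closure properties are axioms in the more general theory of Rolin and Servi [11]. These works leave open the following questions, to which we know of no earlier answer.

*Does every quasianalytic Carleman class generate an o-minimal structure? If not, which classes do?*

**Examples**

1. The sequence $k!\prod_{j=1}^k(\log(j+2))^a$ is strongly log-convex for $a\ge0$. It is quasianalytic if and only if $a\le 1$.
2. Let $\mu_k$ be the least number of the form $2^{j^2}$, $j\ge 0$, with $\mu_k\ge k$. The **staircase sequence** $M_k=\mu_1\cdots\mu_k$ is a quasianalytic weight sequence. It is not strongly log-convex.

The two examples are told apart by the following condition.

**Main Definition**

For a weight sequence $M$ and $k\ge 1$ put
$$\rho_k:=(M_k/k!)^{1/k},\qquad \rho_k^*:=\max(\rho_1,\dots,\rho_k).$$
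We call $M$ **stably quasianalytic** if
$$\sum_{k=1}^\infty\frac1{k\rho_k^*}=\infty .$$

With $\rho_k$ in place of $\rho_k^*$ this is the Denjoy–Carleman condition. The staircase sequence is not stably quasianalytic.

The first question has a negative answer. Counterexamples lie below every non-quasianalytic strongly log-convex sequence, for instance below Example 1 with any $a>1$.

**Theorem A**

*Let $L$ be a strongly log-convex weight sequence which is not quasianalytic. There is a quasianalytic weight sequence $M\le L$ with $M_{p+q}\le4^{p+q}M_pM_q$ such that the following holds. For every nonempty closed $K\subset I$, the zero set of some $G\in\mathcal C^2_M$ projects homeomorphically onto $K$. In particular, a single function of this class defines $\mathbb Z$ over the real field.*

The second question is answered by a dichotomy.

**Theorem B**

*For a weight sequence $M$ the following are equivalent.*

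1. *$M$ is stably quasianalytic.*
2. *There is a quasianalytic strongly log-convex weight sequence $N$ with $\mathcal C^n_M\subset\mathcal C^n_N$ for all $n$.*
3. *$\mathbb R_M$ is o-minimal and polynomially bounded.*
4. *$\mathbb R_M$ does not define $\mathbb Z$.*
5. *The zero set of every $G\in\mathcal C^2_M$ has finitely many connected components.*
6. *For every $G\in\mathcal C_M^2$ with nonempty zero set $Z$ there are $c,d>0$ with $|G|\ge c\operatorname{dist}(\cdot,Z)^d$ on $I^2$.*
7. *For $\Psi\in\mathcal C^2_M$ and $\eta\in\mathcal C^1_M$ with $\eta(I)\subset I$, the function $\Psi(x,\eta(x))$ is identically zero or nowhere flat.*

The regularization $\rho^*$ goes back to Rudin's work [13] on inverse-closed classes, as does the observation that it can destroy quasianalyticity. Rainer and Schindl [8, 9] characterized the classes that are closed under composition. These results concern the Carleman classes in which reciprocals or composites lie. They do not produce a flat function from finitely many members of a quasianalytic class. Indeed, a quotient by a unit is flat only if its numerator is flat. Our main step is to show that a single composition can produce one.

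For this we construct a lacunary Fourier series $\eta$ in the class and divide by $y-\eta(x)$. On the graph of $\eta$, a high frequency in $x$ can be exchanged for a lower frequency times a power of $y$. We iterate the exchange by a contraction argument, modelled on the Banach algebra proof of Weierstraß division (see Grauert and Remmert [3]). If $M$ is not stably quasianalytic, this writes every function of a non-quasianalytic space as $\Psi(x,\eta(x))$ with $\Psi$ in the class. If $M$ is stably quasianalytic, a convexity argument reduces the problem to [12]. So there are three kinds of classes:

| Weight sequence | Zero sets in one variable | Zero sets in two variables | $\mathbb R_M$ |
|---|---|---|---|
| stably quasianalytic | finite or $I$ | finitely many components | o-minimal |
| quasianalytic, but not stably | finite or $I$ | Cantor sets occur | defines $\mathbb Z$ |
| not quasianalytic | Cantor sets occur | Cantor sets occur | defines $\mathbb Z$ |

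Using a decomposition theorem of Mandelbrojt [7], it was shown in [12] that two of the structures constructed there need not have a common o-minimal expansion. Le Gal [6] gave further incompatible pairs. For Carleman classes we determine exactly when this happens.

**Theorem C**

*Let $M^1,\dots,M^s$ be weight sequences and let $M_k:=\max_\nu M^\nu_k$. If $M$ is stably quasianalytic, the structure generated by $\mathbb R_{M^1},\dots,\mathbb R_{M^s}$ is o-minimal. Otherwise it defines $\mathbb Z$. If all $M^\nu$ are strongly log-convex, the first case occurs if and only if $\sum_kM_k^{-1/k}=\infty$.*

Section 1 collects the facts we quote and constructs the weight sequences for Theorem A. Section 2 treats the stably quasianalytic case. Section 3 contains the division theorem, and Section 4 derives Theorems A, B and C.

## Notations

We write $\mathbb N=\{1,2,\dots\}$ and $\mathbb N_0=\mathbb N\cup\{0\}$. For $m\in\mathbb Z$ we put $e_m(x):=e^{\mathrm imx}$. A smooth function is flat at a point if its Taylor series there is zero. Definability is with real parameters.

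We use freely that $(k/e)^k\le k!\le k^k$. We also use Cauchy condensation: for a nondecreasing positive sequence $(\tau_k)$, the series $\sum_k1/(k\tau_k)$ converges if and only if $\sum_h1/\tau_{2^h}$ does.

## 1 Carleman Classes

### 1.1 Weight Sequences

**1.1 Definition** (Associated Function)

For a weight sequence $M$ we put $\mu_k:=M_k/M_{k-1}$ and
$$\omega_M(t):=\log\sup_{p\in\mathbb N_0}\frac{t^p}{M_p}\qquad(t\ge0).$$

**1.2 Remark**

1. We have $1\le\mu_1\le\mu_2\le\cdots\to\infty$ and $M_pM_q\le M_{p+q}$. Each $\mathcal C^n_M$ is an $\mathbb R$-algebra containing the polynomials.
2. The function $\omega_M$ is nondecreasing, $0\le\omega_M(t)\le t$, and $t^p\le M_pe^{\omega_M(t)}$ for all $p$.
3. We have $\omega_M(t)=\sum_{\mu_p\le t}\log(t/\mu_p)$ and $M_p=\mu_p^p\,e^{-\omega_M(\mu_p)}$.

**Proof:**

(1): Monotonicity of $(\mu_k)$ is log-convexity. It gives $M_pM_q\le M_{p+q}$ and $\mu_k\ge M_k^{1/k}\ge k/e$. The last assertion follows from the Leibniz rule.

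(2): Use the definition and $t^p/p!\le e^t$.

(3): The product $t^p/M_p=\prod_{j\le p}(t/\mu_j)$ is maximal when it contains all factors greater than $1$ and none smaller than $1$. ∎

### 1.2 Quasianalyticity

We quote three known results.

**1.3 Fact** (Denjoy–Carleman; see [4, Theorem 1.3.8])

*A weight sequence $M$ is quasianalytic if and only if $\sum_k1/\mu_k=\infty$, and this holds if and only if $\sum_kM_k^{-1/k}=\infty$.*

**1.4 Fact** ([12, Theorem 1]; see also [1, Section 4])

*Let $N$ be a quasianalytic strongly log-convex weight sequence. Then the classes $\mathcal C_N^n$ are closed under composition, and $\mathbb R_N$ is o-minimal and polynomially bounded.*

**1.5 Fact** ([2, 4.14])

*Let $f,g$ be continuous functions on a compact set, definable in a polynomially bounded o-minimal expansion of the real field, with $f^{-1}(0)\subset g^{-1}(0)$. Then $|f|\ge c|g|^d$ for some $c,d>0$.*

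**1.6 Remark**

A stably quasianalytic weight sequence is quasianalytic. For strongly log-convex weight sequences the converse holds.

**Proof:**

We have $k\rho_k/e\le M_k^{1/k}\le k\rho_k\le k\rho_k^*$. If $M$ is strongly log-convex, then $\log(M_k/k!)$ is convex and vanishes at $k=0$, so $\rho_k=\rho_k^*$. Now apply Fact 1.3. ∎

**1.7 Example**

The staircase sequence is quasianalytic but not stably quasianalytic.

**Proof:**

Put $b_j:=2^{j^2}$, so that $\mu_k=b_j$ for $b_{j-1}<k\le b_j$. Each of these blocks contributes at least $1/2$ to $\sum_k1/\mu_k$. Hence the sequence is quasianalytic.

For $p=2b_{j-1}$ we have $M_p/p!=\prod_{k\le p}(\mu_k/k)\ge(b_j/p)^{p/2}$, so $\rho_p\ge2^{j-1}$. The indices $2b_{j-1}\le k<2b_j$ therefore contribute at most $2j/2^{j-1}$ to $\sum_k1/(k\rho_k^*)$. ∎

**1.8 Proposition**

*Let $L$ be a strongly log-convex weight sequence which is not quasianalytic. There is a weight sequence $M\le L$ with $M_{p+q}\le 4^{p+q}M_pM_q$ which is quasianalytic but not stably quasianalytic.*

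**Proof:**

The numbers $\kappa_k:=L_k/(kL_{k-1})\ge1$ are nondecreasing, and $\sum_k1/(k\kappa_k)<\infty$. Put
$$\tau_k:=\min\Big(\sqrt k,\ \min_{1\le j\le k}\kappa_j\sqrt{k/j}\Big).$$
Then $1\le\tau_k\le\kappa_k$, the sequence $(\tau_k)$ is nondecreasing, and $(\tau_k/\sqrt k)$ is nonincreasing. Moreover
$$\frac1{\tau_{2^h}}\le2^{-h/2}+\sum_{h'=0}^h\frac{2^{(h'+1-h)/2}}{\kappa_{2^{h'}}},$$
so $\sum_h1/\tau_{2^h}<\infty$. The terms of this series are nonincreasing, hence $h/\tau_{2^h}\to0$.

Choose $c_j=2^{h_j}$ with $h_{j+1}\ge4h_j\ge4$ and $h_j/\tau_{c_j}\le2^{-j}$. Define
$$\mu_k:=\min\Big(k\tau_k,\ \inf_{j}\max\big(c_j^2,\,k^2/c_j^2\big)\Big),\qquad M_k:=\mu_1\cdots\mu_k .$$
The sequence $(\mu_k)$ is nondecreasing and $k\le\mu_k\le k\kappa_k$. So $M$ is a weight sequence and $M\le L$. For $k\le c_j^2$ we have $\mu_k\le c_j^2$. Thus the indices $c_j^2/2<k\le c_j^2$ contribute at least $1/2$ to $\sum_k1/\mu_k$, and $M$ is quasianalytic.

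The sequence $(\mu_k/k^2)$ is nonincreasing. This has two consequences. First,
$$M_{p+q}\le\binom{p+q}p^2M_pM_q\le4^{p+q}M_pM_q .$$
Second, $M_k\ge(\mu_k/k^2)^kk!^2$, and so $\rho_k\ge\mu_k/(ek)$.

Since $\tau_k\le\sqrt k$, we have $\mu_k=k\tau_k$ unless $c_j<k<c_j^4$ for some $j$. Outside these ranges we get $\rho^*_k\ge\tau_k/e$. In the $j$-th range we get $\rho_k^*\ge\rho_{c_j}\ge\tau_{c_j}/e$. Hence
$$\sum_k\frac1{k\rho_k^*}\le e\sum_k\frac1{k\tau_k}+e\sum_j\frac{3h_j}{\tau_{c_j}}<\infty .$$
∎

## 2 Stable Quasianalyticity and O-Minimality

The next proposition is close to the correspondence between concave weight functions and strongly log-convex sequences in Rainer and Schindl [10]. We give a direct proof.

**2.1 Proposition**

*For every weight sequence $M$ there is a strongly log-convex weight sequence $N$ such that*
$$(2e)^{-k}M_k\le N_k\le k!\,(\rho^*_{2k})^k\qquad(k\ge1).$$

**Proof:**

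Put $s_0:=0$ and $s_q:=\log\rho_q^*$ for $q\ge1$. This sequence is nondecreasing, and $\log(M_q/q!)\le qs_q$. Let $(b_q)$ be the greatest convex minorant of $(qs_q)$. Explicitly,
$$b_q=\inf\big\{(1-\theta)\,p\,s_p+\theta\, l\,s_l\big\},$$
where the infimum is over integers $0\le p\le q\le l$ and $\theta\in[0,1]$ with $(1-\theta)p+\theta l=q$. We have $0\le b_q\le qs_q$. So
$$N_k:=k!\exp(b_{2k}/2)$$
is a strongly log-convex weight sequence and satisfies the upper bound.

For the lower bound fix $k\ge1$, and let $p,l,\theta$ be as above with $q=2k$. Put $w:=\theta l/(2k)\in[0,1]$. Then $1-w\le p/(2k)$ and
$$\tfrac12\big((1-\theta)ps_p+\theta ls_l\big)=k\big((1-w)s_p+ws_l\big).$$
So it suffices to prove
$$\log(M_k/k!)\le k\big((1-w)s_p+ws_l\big)+k\log(2e).\tag{1}$$

If $p\ge k$, this follows from $s_l\ge s_p\ge s_k$.

Let $p<k$, and write $k=(1-\theta')p+\theta'\cdot2k$. For $0\le q\le2k$ we have $\log M_q\le qs_q+q\log(2k)$. Log-convexity of $M$ therefore gives
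$$\log M_k\le k\big((1-w')s_p+w's_{2k}\big)+k\log(2k),\qquad w':=2\theta'.$$
Here $1-w'=p/(2k-p)\ge1-w$. So $0\le w'\le w$. Together with $s_p\le s_{2k}\le s_l$ and $k!\ge(k/e)^k$, this yields (1). ∎

**2.2 Corollary**

*Let $M$ be stably quasianalytic. Then there is a quasianalytic strongly log-convex weight sequence $N$ with $\mathcal C^n_M\subset\mathcal C_N^n$ for all $n$. In particular, $\mathbb R_M$ is o-minimal and polynomially bounded.*

**Proof:**

Take $N$ from Proposition 2.1. The lower bound gives the inclusions. The upper bound gives
$$\sum_kN_k^{-1/k}\ge\sum_k\frac1{k\rho^*_{2k}}\ge\sum_{k\ge2}\frac1{k\rho_k^*}=\infty .$$
So $N$ is quasianalytic. Since $\mathbb R_M$ is a reduct of $\mathbb R_N$, Fact 1.4 finishes the proof. ∎

## 3 Division along a Lacunary Graph

Throughout this section we fix weight sequences $M^1,\dots,M^s$. Their termwise maximum $M$ is again a weight sequence, and
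$$\rho_k^*(M)=\max_\nu\rho^*_k(M^\nu).$$
**We assume that $M$ is not stably quasianalytic.** Theorems A and B need only the case $s=1$.

Put $\omega:=\min_\nu\omega_{M^\nu}$. This function is nondecreasing, and Remark 1.2(2) gives
$$e^{-\omega(t)}\le M_1/t\qquad(t>0).\tag{2}$$

### 3.1 The Frequencies

Fix $h_1\in\mathbb N$ with $2^{h_1}\ge16M_1$. For integers $h\ge h_1$ put
$$g(h):=\frac{\omega(2^h)}{2^h},\qquad g^*(h):=\min_{h_1\le h'\le h}g(h').$$
These numbers are positive by (2).

**3.1 Lemma**

*We have $\sum_{h\ge h_1}g^*(h)<\infty$.*

**Proof:**

Let $h\ge h_1$ be so large that $q:=2^{\lfloor h/2\rfloor}\le2^h/h^3$. By condensation it suffices to show
$$g^*(h)\le\max\Big(\frac1{h^2},\ \frac{2^{h_1}}{\rho_q^*(M)}\Big).$$
Put $\gamma:=g^*(h)\le1$, and assume $\gamma>h^{-2}$. Fix $\nu$, and let $\mu_p$ and $\rho_p$ refer to $M^\nu$. By monotonicity,
$$\omega_{M^\nu}(t)\ge\omega(t)\ge\gamma t/2\qquad(2^{h_1}\le t\le2^h).$$

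Let $P$ be the number of indices $p$ with $\mu_p\le2^h$. Remark 1.2(3) gives $\gamma2^h\le\omega_{M^\nu}(2^h)\le Ph$. Hence $P\ge q$.

Now let $p\le q$, so that $\mu_p\le 2^h$. If $\mu_p<2^{h_1}$, then $\rho_p\le2^{h_1}$. Otherwise Remark 1.2(3) gives
$$M^\nu_p\le\mu_p^p\,e^{-\gamma\mu_p/2}\le p!\,(2/\gamma)^p .$$
In both cases $\rho_p\le2^{h_1}/\gamma$. As $\nu$ and $p\le q$ were arbitrary, $\rho^*_q(M)\le2^{h_1}/\gamma$. ∎

In particular $\liminf_{h\to\infty} g(h)=0$, so the following recursion is well defined.

**3.2 Definition** (Frequencies)

For $k\ge1$ let $h_{k+1}$ be the least integer $h>h_k$ with $g(h)\le g(h_k)/2$. Put
$$n_k:=2^{h_k},\qquad\lambda_k:=\omega(n_k),\qquad r_k:=g(h_k)=\lambda_k/n_k,$$
and
$$\sigma(t):=\min_{k\ge1}\,8r_k(t+n_k)\qquad(t\ge0).$$
The minimum is attained because $r_kn_k=\lambda_k\to\infty$. The function $\sigma$ is positive and nondecreasing.

**3.3 Proposition**

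1. *$n_{k+1}\ge2n_k$ and $r_{k+1}\le r_k/2$ for all $k$.*
2. *$\sum_ke^{-\lambda_k}\le1/8$.*
3. *$\sum_h\sigma(2^h)/2^h<\infty$.*

**Proof:**

(1): This holds by construction.

(2): By inequality (2), the sum is at most $M_1\sum_k1/n_k\le2M_1/n_1\le1/8$.

(3): Let $h_k\le h<h_{k+1}$. Every integer $h'\in[h_1,h]$ satisfies $h_l\le h'<h_{l+1}$ for some $l\le k$. Then $g(h')\ge r_l/2\ge r_k/2$. So $r_k\le2g^*(h)$, and
$$\sigma(2^h)\le8r_k(2^h+n_k)\le32\,g^*(h)\,2^h .$$
Now apply Lemma 3.1. ∎

### 3.2 The Division Theorem

For a weight $w:\mathbb Z\to[1,\infty)$ let $\mathcal B_w$ be the Banach space of series
$$H(x,y)=\sum_{m\in\mathbb Z}\sum_{j\in\mathbb N_0}a_{mj}\,e_m(x)\,y^j,\qquad\|H\|_w:=\sum_{m,j}|a_{mj}|\,w(m)<\infty,$$
with complex coefficients. On $\mathbb R\times I$ these series converge uniformly, and $|H|\le\|H\|_w$. We use the two weights
$$u(m):=e^{\sigma(|m|)},\qquad v(m):=e^{\omega(|m|/2)} .$$

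**3.4 Definition** (Lacunary Graph)

Put $\varepsilon_k:=e^{-2\lambda_k}$ and
$$\zeta:=\sum_{k=1}^\infty\varepsilon_k\,(e_{n_k}+e_{-n_k}).$$
This function is real and even. By Proposition 3.3(2) it lies in $\mathcal B_v$, and
$$|\zeta|\le2\sum_k\varepsilon_k\le1/32 .$$
We write $H\equiv H'$ if $H(x,\zeta(x))=H'(x,\zeta(x))$ for all $x\in\mathbb R$.

The next lemma performs one step of the division by $y-\zeta(x)$.

**3.5 Lemma**

*For every $m\in\mathbb Z$ there are $R_m\in\mathcal B_v$ and $E_m\in\mathcal B_u$ with*
$$e_m\equiv R_m+E_m,\qquad\|R_m\|_v\le u(m),\qquad\|E_m\|_u\le\tfrac12u(m).$$

**Proof:**

Since $\zeta$, $u$ and $v$ are even, we may assume $m\ge0$. Choose $k$ with $\sigma(m)=8r_k(m+n_k)$. Note that $u(m)\ge e^{8\lambda_k}$.

If $m\le2n_k$, then $v(m)\le e^{\lambda_k}\le u(m)$. In this case we take $R_m:=e_m$ and $E_m:=0$.

Let $m>2n_k$. We solve the relation $y\equiv\zeta$ for $\varepsilon_ke_{n_k}$ and multiply by $\varepsilon_k^{-1}e_{m-n_k}$. This gives $e_m\equiv R_m+E_m$ with
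$$E_m:=\varepsilon_k^{-1}e_{m-n_k}\Big(y-\varepsilon_ke_{-n_k}-\sum_{l<k}\varepsilon_l(e_{n_l}+e_{-n_l})\Big),$$
$$R_m:=-\varepsilon_k^{-1}e_{m-n_k}\sum_{l>k}\varepsilon_l(e_{n_l}+e_{-n_l}).$$

**Estimate of $E_m$.** For $l<k$ we have $n_l\le n_k/2$. So every frequency $m'$ occurring in $E_m$ satisfies
$$0<m-2n_k\le m'\le m-n_k/2 .$$
Consequently
$$\sigma(m')\le8r_k(m'+n_k)\le\sigma(m)-4\lambda_k .$$
The absolute values of the coefficients of $E_m$ add up to at most $2/\varepsilon_k=2e^{2\lambda_k}$. Hence
$$\|E_m\|_u\le2e^{-2\lambda_k}u(m)\le\tfrac12u(m).$$

**Estimate of $R_m$.** Let $l>k$. By Proposition 3.3(1) and the choice of $k$,
$$2r_lm\le r_k(m+n_k)\le r_l(m+n_l).$$
So $m\le n_l$. It follows that $|m-n_k\pm n_l|\le2n_l$, and thus $v(m-n_k\pm n_l)\le e^{\lambda_l}$. Hence
$$\|R_m\|_v\le2e^{2\lambda_k}\sum_{l>k}e^{-\lambda_l}\le e^{2\lambda_k}\le u(m).$$
∎

**3.6 Theorem** (Division)

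*For every $H\in\mathcal B_u$ there is $\Phi\in\mathcal B_v$ with $\Phi\equiv H$ and $\|\Phi\|_v\le2\|H\|_u$.*

**Proof:**

By Lemma 3.5 the rules
$$R(e_my^j):=y^jR_m,\qquad E(e_my^j):=y^jE_m$$
define bounded linear maps $R:\mathcal B_u\to\mathcal B_v$ and $E:\mathcal B_u\to\mathcal B_u$ with $\|R\|\le1$ and $\|E\|\le1/2$. Evaluation on the graph of $\zeta$ is continuous on both spaces. So $H\equiv RH+EH$ for every $H\in\mathcal B_u$. By induction,
$$H\equiv\sum_{q=0}^{Q-1}RE^qH+E^QH\qquad(Q\in\mathbb N).$$
The last term tends uniformly to zero on $\mathbb R\times I$. The series $\Phi:=\sum_{q\ge0}RE^qH$ converges in $\mathcal B_v$ and has the required properties. ∎

We translate this into a statement about Carleman classes.

**3.7 Lemma**

*Let $\Phi\in\mathcal B_v$. On $I^2$, the function $\operatorname{Re}\Phi(x,y/4)$ belongs to $\mathcal C^2_{M^1}+\dots+\mathcal C^2_{M^s}$.*

**Proof:**

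Assign to each $m$ an index $\nu$ with $\omega(|m|/2)=\omega_{M^\nu}(|m|/2)$. Let $\Phi_\nu$ be the part of $\Phi$ whose frequencies are assigned to $\nu$. For these frequencies, Remark 1.2(2) gives $|m|^a\le2^aM^\nu_a\,v(m)$. For $|y|\le1/2$, Cauchy's estimate gives $|\partial_y^b\,y^j|\le2^bb!$. So on $\mathbb R\times(-1/2,1/2)$ we may differentiate termwise, and
$$|\partial_x^a\partial_y^b\Phi_\nu|\le2^{a+b}M_a^\nu\,b!\,\|\Phi\|_v\le2^{a+b}M^\nu_{a+b}\|\Phi\|_v .$$
The last step uses $b!\le M_b^\nu$ and Remark 1.2(1). Taking real parts and replacing $y$ by $y/4$ gives the assertion. ∎

From now on we put $\eta:=4\zeta|_I$. Then $|\eta|\le1/8$. Lemma 3.7, applied to $4\zeta$, shows that $\eta\in\mathcal C^1_{M^1}+\dots+\mathcal C^1_{M^s}$.

**3.8 Corollary**

*Let $f\in\mathcal B_u$ be real and independent of $y$. Then there is $\Psi\in\mathcal C^2_{M^1}+\dots+\mathcal C^2_{M^s}$ with $f(x)=\Psi(x,\eta(x))$ for all $x\in I$.*

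**Proof:**

Take $\Phi\equiv f$ from Theorem 3.6, and put $\Psi(x,y):=\operatorname{Re}\Phi(x,y/4)$. ∎

### 3.3 Prescribed Zero Sets

Proposition 3.3(3) implies that $\mathcal B_u$ contains bump functions. The construction is classical (see Ingham [5] and [4, Theorem 1.3.5]).

**3.9 Lemma**

*Let $K\subset I$ be nonempty and closed. There is a real $f\in\mathcal B_u$, independent of $y$, with $f=0$ on $K$ and*
$$0<f(x)\le\exp\big(-1/\operatorname{dist}(x,K)\big)\qquad(x\in I\setminus K).$$

**Proof:**

Let $q_h$ be the least even integer with $q_h\ge\sigma(2^{h+1})+2(h+1)$. By Proposition 3.3(3) we have $\sum_hq_h2^{-h}<\infty$.

Given $0<\delta<1$, choose $h_0\in\mathbb N$ with $e\sum_{h\ge h_0}q_h2^{-h}\le\delta$. For each $h\ge h_0$ take $q_h$ copies of the uniform probability measure on $[-e2^{-h},e2^{-h}]$. The convolution of all these measures is a probability measure on $[-\delta,\delta]$. Its Fourier transform is
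$$\chi(\xi)=\prod_{h\ge h_0}\Big(\frac{\sin(e2^{-h}\xi)}{e2^{-h}\xi}\Big)^{q_h}\in[0,1].$$
If $h\ge h_0$ and $2^h\le|\xi|<2^{h+1}$, then
$$\chi(\xi)\le e^{-q_h}\le e^{-\sigma(|\xi|)}|\xi|^{-2}.$$
So the measure has a continuous density $\varphi_\delta\ge0$, and $\varphi_\delta(0)=\frac1{2\pi}\int\chi>0$.

For $a\in I$, the $2\pi$-periodization of $\varphi_\delta(x-a)$ agrees with $\varphi_\delta(x-a)$ on $I$. Its Fourier coefficients have absolute values $\chi(m)/2\pi$, so it lies in $\mathcal B_u$.

Apply this to every $a\in I\setminus K$ with some $\delta<\operatorname{dist}(a,K)$, and pass to a countable subcover. We obtain nonnegative functions $\psi_1,\psi_2,\dots\in\mathcal B_u$, each vanishing near $K$, such that the sets $\{\psi_j>0\}$ cover $I\setminus K$. Choose $c_j>0$ so small that
$$c_j\|\psi_j\|_u\le2^{-j},\qquad c_j\psi_j\le2^{-j}\exp\big(-1/\operatorname{dist}(\cdot,K)\big)\ \text{ on }I\setminus K .$$
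Then $f:=\sum_jc_j\psi_j$ is as required. If $K=I$, the sum is empty. ∎

Corollary 3.8 and Lemma 3.9 together give the following.

**3.10 Corollary**

*For every nonempty closed $K\subset I$ there is $\Psi_K\in\mathcal C^2_{M^1}+\dots+\mathcal C^2_{M^s}$ such that $\Psi_K(x,\eta(x))=0$ for $x\in K$, and*
$$0<\Psi_K(x,\eta(x))\le\exp\big(-1/\operatorname{dist}(x,K)\big)\qquad(x\in I\setminus K).$$

## 4 Zero Sets and Definability

Put $K_0:=\{0\}\cup\{1/n\mid n\in\mathbb N\}$. An expansion of the real field which defines $K_0$ defines $\mathbb Z$.

**4.1 Proposition**

*Let $M$ be a weight sequence which is not stably quasianalytic. For every nonempty closed $K\subset I$, the zero set of some $G_K\in\mathcal C^2_M$ projects homeomorphically onto $K$. Moreover, each of the conditions (4)–(7) of Theorem B fails.*

**Proof:**

We use Section 3 with $s=1$, so that $\eta\in\mathcal C^1_M$ and $\Psi_K\in\mathcal C^2_M$. By Remark 1.2(1) the function
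$$G_K(x,y):=(y-\eta(x))^2+\Psi_K(x,y)^2$$
lies in $\mathcal C^2_M$. By Corollary 3.10 its zero set is $\{(x,\eta(x))\mid x\in K\}$. This proves the first assertion.

For $K=K_0$, the zero set has infinitely many components and its projection is $K_0$. So (4) and (5) fail.

For $K=\{0\}$ and $x\ne0$, we have $G_K(x,\eta(x))\le e^{-2/|x|}$. The distance from $(x,\eta(x))$ to the zero set is at least $|x|$. So (6) fails.

For $K=[-1,0]$, the function $\Psi_K(x,\eta(x))$ is nonzero and flat at $-1/2$. So (7) fails. ∎

We can now prove the results of the introduction.

**4.2 Proof of Theorem A**

Take $M$ from Proposition 1.8 and apply Proposition 4.1. The single function $G_{K_0}$ defines $\mathbb Z$. ∎

**4.3 Proof of Theorem B**

Corollary 2.2 gives (1) ⇒ (2). Fact 1.4 gives (2) ⇒ (3). It also gives (2) ⇒ (7), because the composite lies in the quasianalytic class $\mathcal C^1_N$.

Condition (3) implies (4) and (5), since a set definable in an o-minimal structure has finitely many connected components. It implies (6) by Fact 1.5.

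Finally, each of (4), (5), (6) and (7) implies (1) by Proposition 4.1. ∎

**4.4 Proof of Theorem C**

The structure generated by the $\mathbb R_{M^\nu}$ is a reduct of $\mathbb R_M$. If $M$ is stably quasianalytic, it is therefore o-minimal by Corollary 2.2.

Otherwise Section 3 applies. The functions $\eta$ and $\Psi_{K_0}$ are finite sums of functions from the given classes, so they are definable. Hence so is
$$K_0=\{x\in I\mid\Psi_{K_0}(x,\eta(x))=0\}.$$

A maximum of strongly log-convex sequences is strongly log-convex. So the last assertion follows from Remark 1.6 and Fact 1.3. ∎

**4.5 Comment**

1. By Example 1.7, the staircase sequence gives an explicit quasianalytic class for which conditions (2)–(7) of Theorem B all fail.
2. The failure already occurs for two regular curves. In Proposition 4.1, replace $\Psi_K$ by $\Psi_K+c(y-\eta(x))$ with $c$ large. The new function has positive derivative in $y$ on $I^2$. Its zero set meets the graph of $\eta$ exactly over $K$.
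3. The structure in [12] also contains the classes of the shifted sequences $(M_{k+j})_k$. The last assertion of Theorem C holds for these larger structures too. If the series diverges, they are reducts of the structure that [12] attaches to the maximum. If it converges, their reducts $\mathbb R_{M^\nu}$ already generate a structure defining $\mathbb Z$.
4. Two variables are necessary for a counterexample to (5) or (6) in a quasianalytic class. We do not know whether the functions of one variable in a quasianalytic class always generate an o-minimal structure.
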